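\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{qs}[thm]{Question}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Int}{Int}

\title{\normalsize\textbf{Annular braids and Polterovich's recurrence question on the two-sphere}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
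\maketitle

\begin{abstract}
Polterovich asked when the iterates of a Hamiltonian diffeomorphism can accumulate at the identity in Hofer's metric.
Alizadeh and Shelukhin recently answered this for closed surfaces of positive genus and left the sphere open.
We settle the sphere: unless a Hamiltonian diffeomorphism has finite order or is a pseudo-rotation, its iterates stay away from the identity in both the Hofer and the spectral metric.
No nondegeneracy is assumed.
The proof turns shearing into an annular braid by taking a commutator with a half twist, and then detects that braid in Floer theory.

The same argument settles the disk for Hofer's metric, and it characterizes the recurrent functions of the moment map on every closed toric manifold.
\end{abstract}

\section{Introduction}
The group $\Ham(M)$ of Hamiltonian diffeomorphisms of a closed symplectic manifold carries two distinguished conjugation-invariant norms.
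Hofer's norm $\|\cdot\|_{\mathrm{Hof}}$ measures the energy needed to generate a map.
The spectral norm $\gamma\le\|\cdot\|_{\mathrm{Hof}}$ is defined by Floer theory.
Call $\phi$ \emph{recurrent} for a norm $\nu$ if $\inf_{k\ge1}\nu(\phi^k)=0$.
A question going back to Polterovich \cite{Pol02} asks whether the identity is the only Hofer-recurrent element when $M$ is symplectically aspherical.
The spectral version was posed in \cite{CGG24}.
Alizadeh and Shelukhin \cite{AS26} proved both versions for closed surfaces of positive genus.

The sphere is different, because it does have recurrent maps.
Maps of finite order are recurrent.
Ginzburg and G\"urel \cite{GG18} showed that every \emph{pseudo-rotation}, that is, every map with exactly two periodic points, is $\gamma$-recurrent.
On the other hand, maps with positive topological entropy are not \cite{CGG24}.
This leaves the following case.

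\begin{qs}[{\cite[Section 1]{AS26}}]\label{qs:sphere}
Let $\phi\in\Ham(S^2)$ have infinite order, at least three periodic points, and zero topological entropy.
Is $\gamma(\phi^k)$ bounded away from zero for $k\ge1$?
\end{qs}

Such a map shears an invariant annulus \cite{FH12}.
The difficulty is to see this in Floer theory.
The periodic orbits may all be degenerate, the invariant sets may be wild, and the annulus is contractible in the sphere.
Moreover, $\gamma$ is bounded on $\Ham(S^2)$, so no growth argument can work.

Our argument can be pictured through a construction of Barbieri, Hanlon, and Hicks \cite{BHH26} in mirror symmetry.
They represent the annular braid group by motions of equal-area faces in a cylinder, realize these motions by Hamiltonian flows, and let the flows act on Floer theory.
We use a half twist $\tau$ like theirs as a probe.
If $f$ shears the two faces exchanged by $\tau$ past each other, then the commutator $\tau^{-1}f\tau f^{-1}$ carries a face around the cylinder.
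This commutator is supported inside the cylinder, however complicated $f$ is elsewhere, and its spectral norm is at most $2\gamma(f)$.
Our main task is to bound that spectral norm from below, uniformly in $f$.

\subsection{Results}
The first result answers Question~\ref{qs:sphere}.

\begin{mainthm}\label{thm:sphere}
If $\phi\in\Ham(S^2)$ has infinite order and at least three periodic points, then
\[
\inf_{k\ge1}\|\phi^k\|_{\mathrm{Hof}}\ \ge\ \inf_{k\ge1}\gamma(\phi^k)\ >\ 0 .
\]
Consequently, the $\gamma$-recurrent elements of $\Ham(S^2)$ are exactly the maps of finite order and the pseudo-rotations.
\end{mainthm}

It follows from a criterion that holds in every dimension.

\begin{mainthm}[Informal version of Theorem~\ref{thm:shear}]\label{thm:informal}
Suppose that $M$ has no homology in odd degrees.
Fix a connected open set $W$, an angle function defined near $\overline W$, and two open subsets of $W$.
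The Hamiltonian diffeomorphisms that preserve $W$ and turn one subset sufficiently many times more than the other have spectral norm bounded away from zero.
\end{mainthm}

We record two further consequences.
The disk is the one compact surface with boundary that is excluded in \cite{AS26}.

\begin{maincor}\label{cor:disk}
The identity is the only Hofer-recurrent compactly supported Hamiltonian diffeomorphism of the open unit disk.
\end{maincor}

The next statement was proved for monotone toric manifolds in \cite{AS26}, where the general case is stated as an expectation.

\begin{maincor}\label{cor:toric}
Let $M$ be any closed symplectic toric manifold with moment map $\mu$, and let $h$ be a smooth function on the moment polytope.
Then $\inf_{t\ge1}\gamma(\phi^t_{h\circ\mu})>0$ if and only if $h$ is not affine.
\end{maincor}

Theorem~\ref{thm:sphere} and Corollary~\ref{cor:disk} use only classical Floer theory.
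In Corollary~\ref{cor:toric}, the definition of $\gamma$ and the facts recalled in Section~\ref{sec:review} rest on virtual techniques with rational coefficients.

\subsection{Related results}
The following works are closest to ours.
\begin{itemize}
\item \c{C}ineli, Ginzburg, and G\"urel \cite{CGG24} bound $\gamma(\phi^k)$ from below using the energy that a Floer cylinder needs in order to approach a hyperbolic orbit.
This treats positive entropy, and also strongly nondegenerate maps of the sphere; see the survey \cite{CGGM26}.
As they do, we combine an energy gap with the inequality of Kislev and Shelukhin \cite{KS21}.
Our gap comes from a winding number and requires no hyperbolicity.
\item Alizadeh and Shelukhin \cite{AS26} split the problem according to entropy and work in an invariant annulus, and we follow them in this.
For an inessential annulus, they construct almost invariant circles and compare the actions and indices of chords.
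For an essential annulus, they use a covering argument going back to Lalonde, McDuff, and Polterovich.
Theorem~\ref{thm:winding} can be read as a covering argument for a cover that exists only over an open subset of $M$.
\item Localizing a conjugation-invariant norm by commutators is a device of Eliashberg and Polterovich \cite{EP93}.
The deformation in Section~\ref{subsec:proof} is the usual proof of the energy--capacity inequality \cite{Ost03,Ush10}.
What is new there is Lemma~\ref{lem:carrier}, which lets us run that proof when nothing in $M$ is displaced.
\end{itemize}
From \cite{BHH26} we take the picture of annular braids in Section~\ref{subsec:example}, but our proofs do not depend on its categorical results.

\subsection{Conjectures and Questions}
The assumption on odd homology enters only through an Euler characteristic count in Lemma~\ref{lem:carrier}.

\begin{conj}
Theorem~\ref{thm:shear} holds on every closed symplectic manifold.
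\end{conj}

Smoothness of $\phi$ is used in both dynamical inputs to Theorem~\ref{thm:sphere}, whereas $\gamma$ extends to area-preserving homeomorphisms of the sphere.

\begin{qs}
Does the lower bound for $\gamma$ in Theorem~\ref{thm:sphere} hold for area- and orientation-preserving homeomorphisms?
\end{qs}

\subsection{Outline}
Section~\ref{sec:review} lists the facts that we quote from Floer theory and works out the model braid.
Section~\ref{sec:braids} converts shearing into a Hamiltonian that winds a ball.
Section~\ref{sec:floer} is the technical part, and bounds the spectral norm of such a Hamiltonian.
Section~\ref{sec:applications} treats the sphere, the disk, and toric manifolds.

\section{A review of spectral norms and annular braids}\label{sec:review}
Let $(M,\omega)$ be closed and connected.
Fix a ground field $\Bbbk$, which is arbitrary for $M=S^2$ and is $\QQ$ in general.
We write $\phi_H^t$ for the flow of $H$ and $\phi_H=\phi_H^1$.
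The Hamiltonians
\[
(H\#G)_t=H_t+G_t\circ(\phi_H^t)^{-1},\qquad \overline H_t=-H_t\circ\phi_H^t
\]
generate $\phi_H^t\phi_G^t$ and $(\phi_H^t)^{-1}$.
We put $\osc G=\max G-\min G$.

\subsection{Spectral invariants}
Let $c(H)$ be the spectral invariant of the fundamental class.
It has the following properties \cite{Sch00,Oh05,Ush10,FOOO19}.
\begin{enumerate}[(S1)]
\item We have $|c(H)-c(G)|\le\int_0^1\max|H_t-G_t|\,dt$ and $c(H\#G)\le c(H)+c(G)$.
The number $c(H)$ is unchanged by reparametrizing time and by composing $H$ with a Hamiltonian diffeomorphism.
\item If $G$ is autonomous and $C^2$-small, then $c(G)=\max G$.
\item The formula $\gamma(H)=c(H)+c(\overline H)$ defines a conjugation-invariant pseudo-norm on the universal cover of $\Ham(M)$, and $\gamma(H)\le\int_0^1\osc H_t\,dt$.
The infimum $\gamma(\phi)=\inf\{\gamma(H)\mid\phi_H=\phi\}$ is a nondegenerate norm on $\Ham(M)$.
\end{enumerate}

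\subsection{The Floer complex}
Let $H$ be one-periodic and nondegenerate.
Its Floer complex $(CF(H),\partial)$ is a vector space over the Novikov field with exponents in $\omega(\pi_2(M))$.
It has one basis element for each contractible one-periodic orbit.
Set $\|z\|=e^{\ell(z)}$, where $\ell(z)$ is the largest action of a capped orbit occurring in $z$.
This is a non-Archimedean norm, and the orbits form an orthogonal basis: $\|\sum a_ix_i\|=\max\|a_ix_i\|$.

A linear map $A$ between finite-dimensional spaces with orthogonal bases has a \emph{singular value decomposition} \cite[Theorem 3.4]{UZ16}.
That is, its source has an orthogonal basis $(v_i)$ such that the nonzero vectors $Av_i$ are orthogonal.
For $A=\partial$, the \emph{boundary depth} $\beta(H)$ is the largest value of $\log(\|v_i\|/\|\partial v_i\|)$ with $\partial v_i\ne0$.
It is $0$ if $\partial=0$.
We use four facts.
\begin{enumerate}[(F1)]
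\item The complex is $\ZZ/2$-graded by the fixed point index, and its homology has dimension $\dim H_*(M;\Bbbk)$.
\item Suppose that a capped orbit $y$ occurs in $\partial x$.
Then $x$ is joined to $y$ by a finite chain of solutions of $\partial_su+J_t(\partial_tu-X_H)=0$ whose total energy is at most $\ell(x)-\ell(y)$.
The family $J_t$ may be taken as close as we like to a fixed compatible $J$.
\item The number $c(H)$ is the infimum of $\ell$ over the cycles in a certain nonzero homology class, and this infimum is attained \cite{Ush08}.
\item We have $\beta(H)\le\gamma(H)$ \cite{KS21}.
For this inequality on a general closed manifold, see \cite{CGG24}.
\end{enumerate}

\subsection{Worked Example: a half twist and a shear}\label{subsec:example}
This example is only motivation.
Consider a graph in a cylinder with two adjacent faces of equal area.
Turning their common edge through half a revolution gives the loop of graphs called $\tau_1$ in \cite[Section 3]{BHH26}.
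Shrink the faces slightly to disks $B_1$ and $B_2$.
The loop is then realized by a compactly supported Hamiltonian isotopy $\tau^t$ whose time-one map $\tau$ exchanges the disks.

Let $f$ be the $k$-th power of a Dehn twist along an essential circle separating $B_1$ from $B_2$.
The isotopy $f\tau^tf^{-1}$ exchanges the disks along an arc that spirals $k$ times.
Hence $\tau^{-1}f\tau f^{-1}$ is a pure annular braid, in which the disks go $k$ times around the cylinder in opposite directions.
The twist $f$ can have arbitrarily thin support, so neither $f$ nor the commutator needs to displace a set of definite area.
In the universal cover of the cylinder, however, the commutator displaces each lift of $B_1$.
This last property survives when $f$ does not preserve the disks.

\section{From shears to braids}\label{sec:braids}
From now on, assume that $H_{\mathrm{odd}}(M;\Bbbk)=0$.
Fix an open set $\Omega\subset M$ and a smooth map $\theta\colon\Omega\to\RR/\ZZ$.
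The \emph{variation} of a path in $\Omega$ is the integral of $d\theta$ along it.

\begin{thm}\label{thm:shear}
Let $W$ be a connected open set with $\overline W\subset\Omega$, and let $V_1,V_2\subset W$ be nonempty open sets.
There are constants $C,\eta>0$ with the following property.
Suppose that $f\in\Ham(M)$ preserves $W$, and that $\theta\circ f-\theta$ has a continuous lift $\Delta\colon W\to\RR$ with
\[
\inf_{V_2}\Delta-\sup_{V_1}\Delta>C .
\]
Then $\gamma(f)\ge\eta$.
\end{thm}

The proof passes through the property seen in Section~\ref{subsec:example}.

\begin{df}\label{df:winds}
Let $B\subset\Omega$ be a smoothly embedded closed ball whose trajectories $\phi_H^t(x)$, $0\le t\le1$, stay in $\Omega$.
We say that $H$ \emph{winds} $B$ if, whenever $x$ and $\phi_H(x)$ both lie in $B$, the trajectory of $x$ closed up by a path in $B$ has nonzero variation.
\end{df}

Equivalently, in the $\ZZ$-cover of $\Omega$ defined by $\theta$, the lifted isotopy moves a lift of $B$ off itself.
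Since $B$ is compact, this condition persists under $C^2$-small changes of $H$.

\subsection{The half twist}
Choose distinct points $p_i\in V_i$.
Since $W$ is connected, there is a Hamiltonian $T$, compactly supported in $W$ and zero for $t$ near $0$ and $1$, whose flow $\tau^t$ exchanges $p_1$ and $p_2$ at time one.
Write $\tau=\tau^1$.
Choose a closed ball $B_1\subset V_1$ around $p_1$ so small that $\tau(B_1)\subset V_2$.

Let $C_0>0$ bound the absolute variation of all paths in $B_1$, and of all the paths $t\mapsto\tau^t(x)$ and $t\mapsto(\tau^t)^{-1}(x)$ with $x\in W$.
Put $C=3C_0$.
None of these choices involves $f$.

\begin{lem}\label{lem:commutator}
Let $f$ be as in Theorem~\ref{thm:shear}, and let $H=\overline T\#(T\circ f^{-1})$.
Then $H$ is supported in $W$, it winds $f(B_1)$, and $\gamma(H)\le2\gamma(f)$.
\end{lem}
\begin{proof}
The claim on the support follows from $f(W)=W$.
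The flow of $H$ is $(\tau^t)^{-1}f\tau^tf^{-1}$.
It represents $\tilde\tau^{-1}\tilde f\tilde\tau\tilde f^{-1}$ for every lift $\tilde f$ of $f$ to the universal cover of $\Ham(M)$.
By (S3), $\gamma(H)\le2\gamma(\tilde f)$, and we take the infimum over $\tilde f$.

For a path in $W$ from $a$ to $b$, applying $f$ changes the variation by $\Delta(b)-\Delta(a)$.
Suppose that $x,x'\in B_1$ and $\phi_H(f(x))=f(x')$.
The closed-up trajectory of $f(x)$ is homotopic in $W$ to the concatenation of three paths:
\begin{itemize}
\item the path $f(\tau^t(x))$, whose variation is within $C_0$ of $\Delta(\tau(x))-\Delta(x)$;
\item the path $(\tau^t)^{-1}(f\tau(x))$, whose variation is within $C_0$ of $0$;
\item the image under $f$ of a path in $B_1$ from $x'$ to $x$, whose variation is within $C_0$ of $\Delta(x)-\Delta(x')$.
\end{itemize}
The total variation is at least $\Delta(\tau(x))-\Delta(x')-C$.
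This is positive because $\tau(x)\in V_2$ and $x'\in V_1$.
\end{proof}

\section{The spectral norm of a winding Hamiltonian}\label{sec:floer}
This section proves the following energy--capacity inequality.
The essential point is that $\delta$ does not depend on $H$ or $B$.

\begin{thm}\label{thm:winding}
For every nonempty compact set $K\subset\Omega$ there is $\delta>0$ with the following property.
Let $H$ be supported in $K$ and wind a ball $B\subset K$.
Let $G$ be autonomous and supported in $\Int B$.
If $\gamma(H)+\osc G<\delta$, then $c(G)\le\gamma(H)$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:shear}]
Take $\delta$ for $K=\overline W$.
Choose a $C^2$-small function $G_1\ge0$ supported in $\Int B_1$, with maximum $a\in(0,\delta/2)$.
Given $f$, let $H$ be as in Lemma~\ref{lem:commutator} and set $G=G_1\circ f^{-1}$.
Then $c(G)=\osc G=a$ by (S1) and (S2).
If $\gamma(H)<a$, Theorem~\ref{thm:winding} applies and gives $a\le\gamma(H)$, a contradiction.
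Thus $2\gamma(f)\ge\gamma(H)\ge a$, and we may take $\eta=a/2$.
\end{proof}

There are three steps in the proof of Theorem~\ref{thm:winding}.
We show that changing the winding number of an orbit costs a definite amount of energy.
We deduce that, when $\gamma$ is small, the spectral invariant is carried by an orbit that does not wind.
Finally, we observe that such orbits cannot see $G$.

\subsection{An energy gap between winding numbers}
Choose a smooth function $\chi\colon M\to[0,1]$, supported in $\Omega$ and equal to $1$ near $K$.
Put
\[
\alpha=\chi\,d\theta,\qquad \Sigma=\overline{\{0<\chi<1\}} .
\]
Then $\alpha$ is a one-form on $M$, the form $d\alpha$ is supported in $\Sigma$, and $\Sigma\cap K=\emptyset$.

Fix a compatible $J$ and use its metric throughout.
Choose a Morse function $m$ without critical points on $\Sigma$; this is possible because a diffeomorphism can move any finite set into $M\setminus\Sigma$.
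Let $L=\max|X_m|$.
By compactness, there are $r,\kappa>0$ such that:
\begin{itemize}
\item the closed $2r$-neighborhood of $\Sigma$ misses $K$;
\item for every $p$ at distance at most $r$ from $\Sigma$, the metric ball $B(p,r)$ carries a function $\xi$ with $|d\xi|\le1$ and $d\xi(X_m)\ge\kappa$.
\end{itemize}
Let $U$ be the open $r$-neighborhood of $\Sigma$.
Fix $\eps_0>0$ such that $\eps_0(\kappa+L)\le r$, and such that $\eps m$ has only constant one-periodic orbits for $0<\eps\le\eps_0$.

\begin{df}
A one-periodic Hamiltonian $F$ is \emph{admissible} if there is $\eps\in(0,\eps_0]$ with $F_t=\eps m$ on $U$ for all $t$.
\end{df}

\begin{lem}\label{lem:loop}
Let $p\in\overline U$ and $0<\eps\le\eps_0$, and suppose that $F_t=\eps m$ on $B(p,r)$ for all $t$.
Then every loop $x\colon\RR/\ZZ\to M$ through $p$ satisfies
\[
\int_0^1|\dot x-X_F(x)|\,dt\ge\kappa\eps .
\]
\end{lem}
\begin{proof}
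If $x$ leaves $B(p,r)$, then the arc from $p$ to the first exit contributes at least $r-\eps L\ge\kappa\eps$.
Otherwise $\int_0^1d\xi(\dot x)\,dt=0$, and so
\[
\int_0^1|\dot x-X_F|\,dt\ge\int_0^1d\xi(X_F-\dot x)\,dt\ge\kappa\eps.\qedhere
\]
\end{proof}

In particular, a one-periodic orbit $x$ of an admissible Hamiltonian misses $\Sigma$.
It therefore lies in $\{\chi=1\}$ or in $\{\chi=0\}$, and its \emph{winding number} $w(x)=\int_x\alpha$ is an integer.
Take $J_t$ so close to $J$ that $|J_tv|\le2|v|$ and $\omega(v,J_tv)\ge|v|^2/2$, and define
\[
\delta=\bigl(1+4\|d\alpha\|_{C^0}(1+L/\kappa)\bigr)^{-1}.
\]

\begin{lem}[Energy gap]\label{lem:gap}
Let $F$ be admissible and nondegenerate.
A Floer cylinder $u$ joining orbits $x$ and $y$ has energy $E(u)\ge\delta\,|w(x)-w(y)|$.
\end{lem}
\begin{proof}
Put $e(s)=\int_0^1|\partial_su(s,t)|^2\,dt$, so that $\int_\RR e(s)\,ds\le2E(u)$.
The Floer equation gives $|\partial_tu-X_F|\le2|\partial_su|$.
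If the loop $u(s,\cdot)$ meets $\Sigma$, then Lemma~\ref{lem:loop} and the Cauchy--Schwarz inequality give $\kappa\eps\le2\sqrt{e(s)}$.
At points mapped to $\Sigma$ we have $|\partial_tu|\le2|\partial_su|+\eps L$.
Hence
\[
\int_0^1|d\alpha(\partial_su,\partial_tu)|\,dt
\le\|d\alpha\|_{C^0}\Bigl(2e(s)+\eps L\sqrt{e(s)}\Bigr)
\le2\|d\alpha\|_{C^0}(1+L/\kappa)\,e(s).
\]
If $u(s,\cdot)$ misses $\Sigma$, the left side is zero.
Now integrate in $s$ and apply Stokes' theorem.
\end{proof}

Write $CF(F)=Z\oplus N$, where $Z$ is spanned by the orbits with $w=0$ and $N$ by the others.
This splitting is graded and orthogonal.

\begin{lem}\label{lem:euler}
If $F$ is admissible and nondegenerate, then $N$ has Euler characteristic zero.
\end{lem}
\begin{proof}
The Hamiltonians $F^\lambda=(1-\lambda)F+\lambda\eps m$, for $0\le\lambda\le1$, are admissible.
Consider the compact set of pairs $(\lambda,x)$ with $x$ fixed by $\phi_{F^\lambda}$.
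On it, both the winding number and the free homotopy class of the orbit are locally constant.
So the pairs whose orbit is contractible and has $w\ne0$ form an open and closed subset.
By homotopy invariance of the fixed point index, their total index is independent of $\lambda$.
For $\lambda=1$ there are no such pairs.
Now use (F1).
\end{proof}

\subsection{The orbit carrying the spectral invariant}

\begin{lem}\label{lem:carrier}
Let $F$ be admissible and nondegenerate, with $\gamma(F)<\delta$.
Then $c(F)$ is the action of a capped orbit with $w=0$.
\end{lem}
\begin{proof}
Put $q=e^{-\delta}$ and $b=\dim H_*(M;\Bbbk)$.
Write $\partial=d+R$, where $d$ preserves $Z$ and $N$, and $R$ exchanges them.
By (F2) and Lemma~\ref{lem:gap}, $\|Rv\|\le q\|v\|$ for all $v$.
The diagonal part of $\partial^2=0$ reads $d^2=-R^2$, so
\begin{equation}\label{eq:square}
\|d^2v\|\le q^2\|v\| .
\end{equation}

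\emph{Step 1: $N$ is almost acyclic.}
Let $Y$ be $Z$ or $N$.
Apply the singular value decomposition to $d$ on each of $Y^{\mathrm{even}}$ and $Y^{\mathrm{odd}}$.
This gives a graded splitting $Y=P_Y\oplus Q_Y$ with
\begin{equation}\label{eq:PQ}
\|dv\|>q\|v\|\ \text{ on }P_Y\setminus\{0\},\qquad \|dv\|\le q\|v\|\ \text{ on }Q_Y .
\end{equation}
In particular, $d$ is injective on $P_Y$.
Also $P_Y\cap dP_Y=0$.
Indeed, if $v=dv'$ with $v,v'\in P_Y$ nonzero, then $\|d^2v'\|>q\|dv'\|>q^2\|v'\|$, contradicting \eqref{eq:square}.

Thus $P_Z^{\mathrm{even}}\oplus dP_Z^{\mathrm{odd}}\subset Z^{\mathrm{even}}$, and likewise with the parities reversed.
So $\dim P_Z$ is at most the smaller of $\dim Z^{\mathrm{even}}$ and $\dim Z^{\mathrm{odd}}$.
The total index of the contractible fixed points is the Euler characteristic of $M$, which is $b$ because $H_{\mathrm{odd}}(M;\Bbbk)=0$.
By Lemma~\ref{lem:euler}, the dimensions of $Z^{\mathrm{even}}$ and $Z^{\mathrm{odd}}$ therefore differ by $b$.
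Hence
\begin{equation}\label{eq:upper}
2\dim P_Z\le\dim Z-b .
\end{equation}

By (F4), $\beta(F)<\delta$.
The singular value decomposition of $\partial$ then gives a subspace of dimension $\rank\partial$ on whose nonzero vectors $\|\partial v\|>q\|v\|$.
On $Q_Z\oplus Q_N$ we have $\|\partial v\|\le q\|v\|$.
These two subspaces meet only in $0$, so by (F1),
\[
\dim Z+\dim N-b=2\rank\partial\le2\dim P_Z+2\dim P_N .
\]
Together with \eqref{eq:upper}, this gives $\dim N\le2\dim P_N$.
We conclude that
\begin{equation}\label{eq:acyclic}
N=P_N\oplus dP_N .
\end{equation}

\emph{Step 2: a minimal cycle has a leading term in $Z$.}
By (F3), there is a cycle $z$ of minimal norm in its homology class with $\ell(z)=c(F)$.
Write $z=z_Z+z_N$.
It suffices to show that $\|z_Z\|=\|z\|$.
Suppose instead that $\|z_Z\|<\|z\|$.

By \eqref{eq:acyclic}, $z_N=v+dy$ with $v,y\in P_N$.
The $N$-component of $\partial z=0$ is $dv=-Rz_Z-d^2y$.
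Using \eqref{eq:square} and \eqref{eq:PQ}, we obtain
\begin{equation}\label{eq:v}
\|v\|\le\max(\|z_Z\|,\,q\|y\|)<\max(\|z\|,\,\|dy\|).
\end{equation}
If $\|dy\|>\|z\|$, then $v=z_N-dy$ has norm $\|dy\|$, contradicting \eqref{eq:v}.
So $\|dy\|\le\|z\|$, and \eqref{eq:v} shows that $\|v\|$ and $q\|y\|$ are both less than $\|z\|$.
But then
\[
z-\partial y=z_Z+v-Ry
\]
is homologous to $z$ and has smaller norm, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:winding}}\label{subsec:proof}
After reparametrizing time, we may assume that $H$ is one-periodic.
Fix a function $\sigma(t)\ge0$ of integral one with support in $(0,1)$.
Fix also a compact neighborhood $K'$ of $K$ contained in $\{\chi=1\}\setminus\overline U$.

\begin{lem}\label{lem:perturb}
There are nondegenerate Hamiltonians $H'$, arbitrarily $C^\infty$-close to $H$, such that $\phi_{H'}^t(B)\subset K'$ for $0\le t\le1$, and such that
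\[
F^s=H'\#(s\sigma G)
\]
is admissible for every $s\in[0,1]$ and nondegenerate for almost every $s$.
\end{lem}
\begin{proof}
For small $\eps$, the Hamiltonian $H+\eps m$ equals $\eps m$ on the $2r$-neighborhood of $\Sigma$.
By Lemma~\ref{lem:loop}, none of its one-periodic orbits meets $\overline U$.
A generic small perturbation supported away from $\overline U$ therefore gives a nondegenerate admissible Hamiltonian $H_1$.

Choose functions $A_1,\dots,A_l$, supported in $\Int K'$, whose Hamiltonian vector fields span $TM$ along $B$.
For small $v\in\RR^l$, put $A_v=\sum v_iA_i$ and $H'=H_1\#(\sigma A_v)$.
Then $H'$ is nondegenerate.
The flow of $H$ preserves $\Int K'$.
So if $H_1$ is close to $H$ and $v$ is small, the sets $\phi^t_{H_1}(\supp A_i)$ and $\phi^t_{H'}(B)$ lie in $K'$.
Hence $F^s=H_1$ on $U$, and $F^s$ is admissible.

The time-one map of $F^s$ is $\Phi_{s,v}=\phi_{H_1}\phi_{A_v}\phi_{sG}$.
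Off $\supp G$ it agrees with $\phi_{H'}$, so its fixed points there are nondegenerate.
For $x\in B$, the map $v\mapsto\Phi_{s,v}(x)$ is a submersion on a neighborhood of $0$ that is independent of $x$ and $s$.
By parametric transversality, for each $s$ and almost every $v$ in this neighborhood, the fixed points in $\Int B$ are nondegenerate too.
By Fubini's theorem, almost every small $v$ has the required property.
\end{proof}

Choose $H'$ so close to $H$ that it winds $B$ and that $\gamma(H')+\osc G<\delta$.
Then $\gamma(F^s)<\delta$ for all $s\in[0,1]$.

Consider a one-periodic orbit of $F^s$ starting at a point $x\in B$, and put $x'=\phi_{sG}(x)\in B$.
The orbit is homotopic in $K'$ to a path in $B$ from $x$ to $x'$, followed by the $H'$-trajectory from $x'$ to $x$.
Since $H'$ winds $B$ and $\alpha=d\theta$ on $K'$, this orbit has $w\ne0$.
Therefore every orbit with $w=0$ starts outside $B$.
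Such an orbit is also an orbit of $H'$, and it has the same action for each capping.

By Lemma~\ref{lem:carrier}, $c(F^s)$ lies in the action spectrum of $H'$ for almost every $s$.
This spectrum is countable.
The function $s\mapsto c(F^s)$ is Lipschitz by (S1), so it sends the remaining null set of parameters to a null set.
Its image is thus an interval of measure zero, and so $c(F^1)=c(F^0)=c(H')$.
The triangle inequality now gives
\[
c(G)=c(\sigma G)\le c(\overline{H'})+c(F^1)=\gamma(H').
\]
Letting $H'$ tend to $H$ completes the proof. \qed

\section{Applications}\label{sec:applications}

\subsection{The sphere}
We quote one result for each value of the entropy.

\begin{thm}[{\cite[Theorem 3.1 and Example 3.2]{CGG24}}]\label{thm:CGG}
If $\phi\in\Ham(S^2)$ has positive topological entropy, then $\liminf_{k\to\infty}\gamma(\phi^k)>0$.
\end{thm}

\begin{thm}[{\cite[Theorems 1.2 and 1.4]{FH12}}]\label{thm:FH}
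Let $\phi\in\Ham(S^2)$ have infinite order, zero topological entropy, and at least three fixed points.
Then there is a $\phi$-invariant open annulus $\Omega\subset S^2$ without fixed points, together with a compactification of $\Omega$ to a closed annulus $\Omega_c$ on which $\phi$ extends to a homeomorphism.
The rotation number $\rho\colon\Omega_c\to\RR/\ZZ$ of this extension is defined everywhere, continuous, and nonconstant.
\end{thm}

To spell out the last sentence, let $\theta_c\colon\Omega_c\to\RR/\ZZ$ be an angular coordinate.
Let $D_1$ be a continuous real lift of $\theta_c\circ\phi-\theta_c$, and put $D_k=\sum_{j=0}^{k-1}D_1\circ\phi^j$.
Then $D_k/k$ converges pointwise to a function $\tilde\rho$ whose reduction modulo $\ZZ$ is $\rho$.

\begin{proof}[Proof of Theorem~\ref{thm:sphere}]
Since $\phi$ has infinite order and $\gamma$ is nondegenerate, it suffices to prove that $\liminf\gamma(\phi^k)>0$.
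Because $\gamma(\phi^{jk})\le j\gamma(\phi^k)$, it also suffices to prove this for some iterate of $\phi$.
By Theorem~\ref{thm:CGG}, we may thus assume that $\phi$ satisfies the hypotheses of Theorem~\ref{thm:FH}.

\emph{Choice of $W$.}
The function $\rho$ is constant on each boundary circle of $\Omega_c$.
There is a point $p$ at which $\rho$ is not locally constant and takes neither boundary value.
Otherwise $\rho$ would take only countably many values, and it would be constant by connectedness.

Let $I$ be a closed arc that contains $\rho(p)$ in its interior and avoids the boundary values.
Then $\rho^{-1}(I)$ is a compact invariant subset of $\Omega$.
Let $W$ be the component of the open set $\rho^{-1}(\Int I)$ containing $p$.
Then $\overline W\subset\Omega$, and $\rho$ is nonconstant on $W$.
The map $\phi$ permutes the components of $\rho^{-1}(\Int I)$ and preserves area, so $\phi^j(W)=W$ for some $j\ge1$.

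\emph{Choice of $V_1$ and $V_2$.}
Choose $\eps>0$ and nonempty open sets $W_1,W_2\subset W$ such that $\rho(W_1)$ and $\rho(W_2)$ are at distance at least $7\eps$ in $\RR/\ZZ$.
The closed sets
\[
S_n=\{x\in\Omega_c \mid |D_k(x)/k-D_l(x)/l|\le\eps\text{ for all }k,l\ge n\}
\]
increase with $n$ and cover $\Omega_c$.
By Baire's theorem, some $S_n$ contains nonempty open sets $V_1\subset W_1$ and $V_2\subset W_2$.
Shrink them so that $D_n/n$ varies by at most $\eps$ on each, and pick $x_i\in V_i$.
Then $|D_k/k-\tilde\rho(x_i)|\le3\eps$ on $V_i$ for all $k\ge n$.
After relabeling if necessary, $\tilde\rho(x_2)-\tilde\rho(x_1)\ge7\eps$.
Therefore
\begin{equation}\label{eq:shear}
\inf_{V_2}D_k-\sup_{V_1}D_k\ge\eps k\qquad\text{for all }k\ge n .
\end{equation}

\emph{Conclusion.}
Approximate $\theta_c$ on $\Omega$ by a smooth map $\theta=\theta_c+\zeta$, where $\zeta$ is continuous and real-valued with $|\zeta|\le1$.
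Then $D_k+\zeta\circ\phi^k-\zeta$ lifts $\theta\circ\phi^k-\theta$ and differs from $D_k$ by at most $2$.
By \eqref{eq:shear}, Theorem~\ref{thm:shear} applies to $f=\phi^{jk}$ for all large $k$.
It gives $\gamma(\phi^{jk})\ge\eta$, with $\eta$ independent of $k$.

For the last assertion, recall that every element of $\Ham(S^2)$ has at least two fixed points.
So a $\gamma$-recurrent map has finite order or is a pseudo-rotation.
Conversely, maps of finite order are recurrent, and pseudo-rotations are $\gamma$-recurrent by \cite{GG18}.
\end{proof}

\subsection{The disk}
\begin{proof}[Proof of Corollary~\ref{cor:disk}]
Embed the disk symplectically in a sphere, and extend $\phi\ne\mathrm{id}$ by the identity.
This does not increase the Hofer norm of any iterate.
The extension fixes a nonempty open set pointwise.
It has infinite order, since a map of finite order is an isometry of some metric, and an isometry fixing an open set is the identity.
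Now apply Theorem~\ref{thm:sphere}.
\end{proof}

\subsection{Toric manifolds}
\begin{proof}[Proof of Corollary~\ref{cor:toric}]
If $h$ is affine, the flow is a one-parameter subgroup of the acting torus.
It then returns arbitrarily close to the identity of the torus at arbitrarily large times, so the infimum is zero.

Suppose that $h$ is not affine, and let $P$ be the interior of the moment polytope.
On $\Omega=\mu^{-1}(P)$ there are action-angle coordinates $(p,q)\in P\times(\RR/\ZZ)^n$ in which
\[
\phi^t_{h\circ\mu}(p,q)=(p,\,q+t\nabla h(p)).
\]
Some partial derivative $\partial_ih$ is nonconstant on $P$.
Choose small open balls $P_1,P_2$ with $\inf_{P_2}\partial_ih>\sup_{P_1}\partial_ih$, and a connected open set $P'\supset P_1\cup P_2$ with closure in $P$.

A closed toric manifold has no odd homology.
So Theorem~\ref{thm:shear} applies with
\[
\theta=q_i,\qquad W=\mu^{-1}(P'),\qquad V_1=\mu^{-1}(P_1),\qquad V_2=\mu^{-1}(P_2),\qquad \Delta=t\,\partial_ih .
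\]
It gives $\gamma(\phi^t_{h\circ\mu})\ge\eta$ for all large $t$.
For every $t>0$ the function $t\,\partial_ih$ takes noninteger values, so $\phi^t_{h\circ\mu}\ne\mathrm{id}$.
The continuous function $t\mapsto\gamma(\phi^t_{h\circ\mu})$ therefore also has a positive lower bound on each compact subinterval of $[1,\infty)$.
\end{proof}

\end{document}
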